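# Sharp Landau damping rates for plasma oscillations in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson system, linearized at a Maxwellian, in an arbitrary smooth bounded domain with a specularly reflecting wall. When the Debye length $\delta$ is small, the electric field oscillates at the plasma frequency. On a torus these oscillations are damped at a rate that is exponentially small in $\delta^{-2}$. We prove that a wall replaces this rate by a power law. For a grounded wall, in every domain, the modes are those of the clamped buckling problem and each one is damped at a rate of exact order $\delta^5$. For the Neumann condition, the rate is $\delta^3$ times a boundary integral involving the curvature. The coefficients are explicit. The resulting approximation is justified on the damping time scale, and uniformly for all times when the coefficients are positive. No assumption is made on the billiard dynamics.

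**Key-words:** Landau damping, Langmuir waves, specular reflection, Debye length, boundary layers, effective models.

## 1. Introduction

Landau damping is the decay of the electric field in a plasma without collisions. For a wave number $k$ and a small Debye length $\delta$, Landau [18] found that the oscillations of a Maxwellian plasma decay at a rate of order
$$(\delta|k|)^{-3}\exp\big(-1/(2\delta^2|k|^2)\big).$$
The mathematical theory is well developed when there is no wall. We refer to [5] for the linear problem, to [21] for a proof of Landau's law, and to [20, 2] for the nonlinear problem on the torus. Inhomogeneous equilibria in one dimension have been treated by spectral methods [7, 24].

A confined plasma raises the same question: how long do its oscillations last? Flat reflecting walls can be removed by the method of images. Landau treated the half-space in the second part of [18]. Bohm and Gross [3] observed that a standing wave can form without loss at a flat reflecting sheath, and the slab was studied as the "plasma capacitor" problem [23, 9]. Damping by finite size also appears in the physics literature for surface plasmons [17] and for localized waves [22].

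For curved walls there is no Fourier decomposition. The rigorous results known to us concern existence of solutions [15] or relaxation caused by collisions [8]. To our knowledge, the collisionless damping rate has not been determined for a general domain.

The purpose of this paper is to determine it for the linearized equations, in every smooth bounded domain of dimension $d\ge2$. The answer is a power of $\delta$, with a coefficient given by an integral over the wall. Two difficulties have to be overcome.

- The first is stability. The plasma frequency is embedded in the continuous spectrum of the particle motion, which is an arbitrary billiard. Moreover, the dielectric response has opposite signs at long and short wavelengths, so that the field equation is not coercive. Section 5 gives a uniform estimate that uses no information on the trajectories.
- The second is the size of the effect. The damping comes from a kinetic layer of width $\delta$, and only appears at order three or five in the frequency. Section 6 computes it by functional calculus, which avoids any analysis of grazing rays.

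Several of our tools are known. The self-adjoint Vlasov–Ampère formulation is used in [7, 24]. A stability proof by contradiction, using first the imaginary and then the real part of an energy identity, is used for the skin effect in [11]. Our weak limits in the layer are a form of two-scale convergence [1]. The passage from a Schur complement to an approximation valid for all times follows the theory of metastable states [14, 16].

Section 2 presents the model and Section 3 the results. Section 4 reduces the problem to an equation for the field, which is analyzed in Sections 5 and 6. The main theorem is proved in Section 7. The elliptic facts that we need are in Appendix A.

## 2. Description of the plasma model

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$. We denote by $\nu$ the distance to $\Gamma$, by $n=\nabla\nu$ the inward normal and by $\mathcal C=\nabla n$ the curvature tensor. This tensor is symmetric and $\mathcal Cn=0$. We extend $n$ and $\mathcal C$ smoothly from a neighborhood of $\Gamma$ to $\overline\Omega$. For $y\in\Gamma$ we set $R_yv=v-2(v\cdot n(y))n(y)$.

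Time is measured in units of the inverse plasma frequency and velocity in units of the thermal speed. The electron distribution is $M(1+f)$, with $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$, and the ions are fixed. The linearized system is
$$
\begin{cases}
\partial_tf+\delta\,v\cdot\nabla_xf=v\cdot E & \text{in }\Omega\times\mathbb R^d,\\
E=\nabla\phi,\quad \delta\operatorname{div}E=\int fM\,dv&\text{in }\Omega,\\
f(t,y,v)=f(t,y,R_yv)&\text{for }y\in\Gamma .
\end{cases}\tag{2.1}
$$
We consider the two usual conditions for the potential on $\Gamma$. With each of them we associate a space of fields and an exponent:
$$
\begin{array}{llll}
\text{(D)}&\phi=0,&\mathcal G=\nabla H^1_0(\Omega),&\kappa=5,\\
\text{(N)}&\partial_\nu\phi=0,&\mathcal G=\nabla H^1(\Omega),&\kappa=3.
\end{array}
$$
All spaces are complex. We write $(\cdot,\cdot)$ for the scalar product of $L^2(\Omega)$ and $P$ for the orthogonal projection of $L^2(\Omega)^d$ onto $\mathcal G$.

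### 2.1. Existence, uniqueness and energy

The billiard flow in $\Omega$ is defined almost everywhere for all times and preserves Lebesgue measure [4, Ch. 6]. It therefore defines $-iv\cdot\nabla_x$ as a self-adjoint operator in $L^2_M=L^2(M\,dx\,dv)$. Set $j[f]=\int vfM\,dv$. The operator
$$\mathbb H^\delta(f,E)=\big(-i\delta\,v\cdot\nabla_xf+i\,v\cdot E,\ -iPj[f]\big)$$
is a bounded symmetric perturbation of the transport part, and is thus self-adjoint in $L^2_M\oplus\mathcal G$.

The Poisson equation, with its boundary condition, says that $(f,E)$ is orthogonal to $(\psi,\delta\nabla\psi)$ for all $\psi\in H^1_0(\Omega)$ in case (D), and for all $\psi\in H^1(\Omega)$ in case (N). Differentiating this relation in time gives $\partial_tE=-Pj[f]$. Conversely, these vectors belong to $\ker\mathbb H^\delta$, so the relation is preserved by $e^{-it\mathbb H^\delta}$. Hence, for data satisfying the Poisson equation, (2.1) has the unique solution
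$$(f^\delta,E^\delta)(t)=e^{-it\mathbb H^\delta}(f^\delta,E^\delta)(0).$$
Its norm is conserved, and it is real if the data are real.

### 2.2. Plasma oscillations

For $\delta=0$, the eigenvectors of $\mathbb H^0$ for the eigenvalue $1$ are
$$\Phi u=(i\,v\cdot u,\ u),\qquad u\in\mathcal G.$$
Their conjugates correspond to $-1$, and the rest of the space is $\ker\mathbb H^0$. We consider real data that converge to an arbitrary oscillating state:
$$E^\delta(0)\to E_0\ \text{ in }L^2(\Omega),\qquad f^\delta(0)\to v\cdot j_0\ \text{ in }L^2_M,\qquad E_0,j_0\in\mathcal G.\tag{2.2}$$
The limit is $\operatorname{Re}\Phi(E_0-ij_0)$. This covers the classical density perturbation $f^\delta(0)=\delta\rho_0(x)$, for any $\rho_0\in L^2(\Omega)$, of mean zero in case (N).

## 3. Statement of the results

### 3.1. The limiting modes

Let $V=\{u\in\mathcal G\cap H^1(\Omega)^d:\ u\cdot n=0\text{ on }\Gamma\}$. Let $L$ be the self-adjoint operator in $\mathcal G$ defined by the form
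$$\ell(u,u')=\int_\Omega 2\,\nabla u:\nabla\bar u'+\operatorname{div}u\,\operatorname{div}\bar u',\qquad u,u'\in V.$$
By Lemma A.1, $L$ is positive with compact resolvent, and its eigenspaces $\mathcal N_\lambda$ consist of smooth fields $u=\nabla\phi$. The potentials satisfy $3\Delta^2\phi+\lambda\Delta\phi=0$ in $\Omega$, with the boundary conditions
$$
\text{(D)}\quad\phi=\partial_\nu\phi=0,\qquad\qquad
\text{(N)}\quad\partial_\nu\phi=0,\quad 3\partial_\nu\Delta\phi=2\operatorname{div}_\Gamma(\mathcal C\nabla\phi).
$$
The first of these is the buckling problem for a clamped plate.

### 3.2. The effective operators

Landau's dielectric function at the plasma frequency is
$$\varepsilon(\xi)=1-\frac1{\sqrt{2\pi}}\int_{\mathbb R}\frac{r^2e^{-r^2/2}}{1+i0-\xi r}\,dr .$$
It has positive imaginary part for $\xi\neq0$. We define the universal constant
$$\zeta=\frac1\pi\int_0^\infty\Big(\frac{15}{\xi^2}-\frac3{\xi^4}-\frac9{\xi^2\varepsilon(\xi)}\Big)d\xi,
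\qquad \operatorname{Im}\zeta=\frac9\pi\int_0^\infty\frac{\operatorname{Im}\varepsilon(\xi)}{\xi^2|\varepsilon(\xi)|^2}\,d\xi>0 .$$
The singular terms cancel at $\xi=0$; see (6.5).

For $u=\nabla\phi$ and $u'=\nabla\phi'$ in $\mathcal N_\lambda$, the following formulas define operators $Z_\lambda$ and $S_\lambda$ in $\mathcal N_\lambda$. In case (N), $S_\lambda=0$ and
$$(Z_\lambda u,u')=4i\sqrt{2/\pi}\int_\Gamma\mathcal Cu\cdot\mathcal C\bar u' .\tag{3.1}$$
In case (D), with $|\mathcal C|^2$ the sum of the squared principal curvatures,
$$(Z_\lambda u,u')=\zeta\int_\Gamma\partial_\nu^3\phi\;\partial_\nu^3\bar\phi'+18i\sqrt{2/\pi}\int_\Gamma|\mathcal C|^2\,\partial_\nu^2\phi\;\partial_\nu^2\bar\phi',\tag{3.2}$$
$$(S_\lambda u,u')=\int_\Omega\Big(3\,\nabla^3\phi:\nabla^3\bar\phi'+\frac92\,\nabla\Delta\phi\cdot\nabla\Delta\bar\phi'\Big)-\frac58\lambda^2(u,u').$$
The operator $S_\lambda$ is Hermitian and only shifts the frequency. The effective operator is
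$$H^\delta_\lambda=1+\frac{\delta^2\lambda}2+\delta^4S_\lambda-\delta^\kappa Z_\lambda .$$
Let $0\le\gamma_\lambda^-\le\gamma_\lambda^+$ be the extreme values of $\operatorname{Im}(Z_\lambda u,u)$ on the unit sphere of $\mathcal N_\lambda$. The following lemma is proved in Appendix A.

**Lemma 3.1.** *In case* (D), *$\gamma_\lambda^->0$ for every $\lambda$. In case* (N), *$\gamma_\lambda^+>0$ for infinitely many $\lambda$, and $\gamma_\lambda^->0$ unless the overdetermined problem*
$$3\Delta\phi+\lambda\phi=0\ \text{ in }\Omega,\qquad\partial_\nu\phi=0,\quad\mathcal C\nabla\phi=0\ \text{ on }\Gamma\tag{3.3}$$
*has a nonzero solution.*

### 3.3. Convergence and damping rates

For data (2.2), we write $E_0-ij_0=\sum_\lambda u_\lambda$ with $u_\lambda\in\mathcal N_\lambda$, and set
$$E^\delta_{\rm app}(t)=\operatorname{Re}\sum_\lambda e^{-itH^\delta_\lambda}u_\lambda .$$

**Theorem 3.2.** *For every $T>0$,*
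$$\lim_{\delta\to0}\ \sup_{0\le t\le T\delta^{-\kappa}}\|E^\delta(t)-E^\delta_{\rm app}(t)\|_{L^2(\Omega)}=0 .$$
*If $\gamma_\lambda^->0$ whenever $u_\lambda\ne0$, which always holds in case* (D), *then*
$$\lim_{\delta\to0}\ \sup_{t\ge0}\|E^\delta(t)-E^\delta_{\rm app}(t)\|_{L^2(\Omega)}=0 .$$

We measure the energy of the oscillation by $W^\delta(t)=\frac1\pi\int_t^{t+2\pi}\|E^\delta(s)\|^2ds$.

**Corollary 3.3.** *Uniformly for bounded $\tau\ge0$,*
$$\sum_\lambda e^{-2\gamma^+_\lambda\tau}\|u_\lambda\|^2-o(1)\ \le\ W^\delta(\tau\delta^{-\kappa})\ \le\ \sum_\lambda e^{-2\gamma^-_\lambda\tau}\|u_\lambda\|^2+o(1).$$
*Under the positivity assumption of Theorem 3.2, this is uniform for all $\tau\ge0$. If moreover $(E_0,j_0)\ne0$, then for any times $t_\delta\ge0$,*
$$W^\delta(t_\delta)\to\|E_0\|^2+\|j_0\|^2\iff\delta^\kappa t_\delta\to0,\qquad\quad W^\delta(t_\delta)\to0\iff\delta^\kappa t_\delta\to\infty .$$

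Thus the lifetime of plasma oscillations in any smooth grounded vessel is of order exactly $\delta^{-5}$.

**Remark 3.4.** If $\Gamma$ is connected and $\det(\mathcal C|_{n^\perp})\ne0$ on a dense subset, (3.3) is Schiffer's problem: $\phi$ is a Neumann eigenfunction that is constant on $\Gamma$. The radial modes of a ball are examples. The same exception occurs in the viscous damping of sound [6]. For such modes our result only says that no damping occurs on the time scale $\delta^{-3}$.

## 4. Reduction to an equation for the field

### 4.1. Preliminary material

**Polar coordinates.** We give the unit sphere $\mathbb S$ the invariant measure $d\theta$ of total mass $d$. Let $p(r)$ be the probability density on $\mathbb R$ proportional to $|r|^{d+1}e^{-r^2/2}$, and let $m_j$ be its moments. In particular $m_2=d+2$. Then
$$\int_{\mathbb R^d}g(v)M\,dv=\int_{\mathbb S}\int_{\mathbb R}g(r\theta)\,r^{-2}p(r)\,dr\,d\theta .\tag{4.1}$$
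Let $\mathcal H=L^2(\Omega\times\mathbb S)$, with scalar product $\langle\cdot,\cdot\rangle$. The map $Ju=\theta\cdot u$ is an isometry from $L^2(\Omega)^d$ into $\mathcal H$.

**The billiard generator.** Let $K=-i\theta\cdot\nabla_x$ be the self-adjoint generator of the unit speed billiard flow in $\mathcal H$. It anticommutes with complex conjugation and with the reversal $\theta\mapsto-\theta$. For $h\in L^2(\mathbb S;H^1(\Omega))$ and $y\in\Gamma$, we set
$$\theta_n=\theta\cdot n(y),\qquad h_o(y,\theta)=\tfrac12\big(h(y,\theta)-h(y,R_y\theta)\big).$$
If $h_o=0$, then $h$ is absolutely continuous along almost every trajectory, so $h\in D(K)$. We use no other property of $K$.

In particular $JV\subset D(K)$. Since $\nabla u$ is symmetric, (4.1) and the Gaussian fourth moments give
$$m_2\langle KJu,KJu'\rangle=\ell(u,u'),\qquad u,u'\in V.\tag{4.2}$$
For $u\in V\cap H^2$, tangential differentiation of $u\cdot n=0$ gives
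$$\big(\theta\cdot(\nabla u)\theta\big)_o=-2\theta_n\,\theta\cdot\mathcal Cu .\tag{4.3}$$

### 4.2. The dielectric operator

For $k\in\mathbb R$, $j\ge0$ and non-real $\omega$, define
$$D_j(k,\omega)=-\omega^{-2j}\int_{\mathbb R}\frac{r^{2j}p(r)}{\omega-kr}\,dr,\qquad q_j=(1+k^2)D_j .$$
Since $p$ is even, these functions are even in $k$ and
$$D_j=-m_{2j}\,\omega^{-2j-1}+k^2D_{j+1}.\tag{4.4}$$
Let $\mathcal U=\{\operatorname{Im}\omega\ge0,\ |\omega-1|\le1/2\}$.

**Lemma 4.1.** *For $j\ge1$, $q_j$ extends continuously to $[-\infty,\infty]\times\mathcal U$. Moreover*
$$q_1(0,1)=-m_2,\qquad q_1(\pm\infty,1)=1,\qquad\operatorname{Im}q_1(k,1)>0\ \text{ for }0<|k|<\infty .$$

*Proof.* The function $p_j=r^{2j}p$ has two integrable derivatives, so $\hat p_j\in L^1$. For $k\neq0$ and $\operatorname{Im}\omega>0$,
$$D_j(k,\omega)=\frac{i\,\omega^{-2j}}{|k|}\int_0^\infty e^{i\omega s/|k|}\,\hat p_j(s)\,ds .$$
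Hence $D_j$ is continuous on $\{k\ne0\}\times\mathcal U$ and $|D_j|\le C_j/|k|$. Inserting this bound in (4.4) gives limits, uniform in $\omega$, for $D_j$ at $k=0$ and for $k^2D_{j+1}$ at infinity. Finally $\operatorname{Im}D_1(k,1)=\pi|k|^{-3}p(1/k)$. $\square$

We set
$$c(k)=(1+k^2)^{-1/2},\qquad b(k)=k\,c(k),\qquad Bw=b(\delta K)Jw .$$
The dielectric operator is $A(\omega)=\omega+PJ^*D_0(\delta K,\omega)J$, acting in $\mathcal G$. By (4.4),
$$(A(\omega)w,w')=(\omega-\omega^{-1})(w,w')+\langle q_1(\delta K,\omega)Bw,Bw'\rangle .\tag{4.5}$$
It extends to a norm continuous function on $\mathcal U$. As $q_1$ is even in $k$, we have the symmetry
$$A(\omega)^*w=\overline{A(\omega)\bar w}.\tag{4.6}$$
For non-real $\omega$, we have $A(\bar\omega)=A(\omega)^*$ and $|\operatorname{Im}(A(\omega)w,w)|\ge|\operatorname{Im}\omega|\,\|w\|^2$. Hence $A(\omega)$ is invertible.

**Lemma 4.2.** *Let $\Pi(f,E)=E$. For $u\in\mathcal G$ and non-real $\omega$,*
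$$\Pi(\mathbb H^\delta-\omega)^{-1}\Phi u=u-(1+\omega)A(\omega)^{-1}u,$$
$$\big((\mathbb H^\delta-\omega)^{-1}\Phi u,\Phi u\big)=(2+\omega)\|u\|^2-(1+\omega)^2(A(\omega)^{-1}u,u).$$

*Proof.* The equation $(\mathbb H^\delta-\omega)(f,E)=\Phi u$ reads
$$f=i(\delta|v|K-\omega)^{-1}v\cdot(u-E),\qquad -iPj[f]=u+\omega E .$$
By (4.1) and reversal symmetry, the first relation gives $-iPj[f]=(A(\omega)-\omega)(u-E)$. Hence $A(\omega)(u-E)=(1+\omega)u$, which is the first formula. The scalar product in the second formula equals $(-iPj[f],u)+(E,u)=\|u\|^2+(1+\omega)(E,u)$. $\square$

## 5. A uniform a priori estimate

In Sections 5 and 6 we fix an eigenvalue $\lambda$. We write $\mathcal N=\mathcal N_\lambda$ and denote by $\mathcal N^\perp$ its orthogonal complement in $\mathcal G$. Both spaces are stable under conjugation. We let $\delta\to0$ along a sequence and write $A=A(\omega)$, where $\omega=\omega(\delta)$ satisfies
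$$\operatorname{Im}\omega\ge0,\qquad\omega=1+\frac{\delta^2\lambda}2+\begin{cases}O(\delta^3)&\text{in case (N)},\\ O(\delta^4)&\text{in case (D)}.\end{cases}\tag{5.1}$$
Since the sequence is arbitrary, our estimates are uniform on each such window of frequencies. By Lemma 4.1, $q_j(\cdot,\omega)\to q_j(\cdot,1)$ uniformly. Constants $C$ are independent of $\delta$.

### 5.1. An adapted norm

For $w\in\mathcal G$ we set
$$w_1=(1+\delta^2L)^{-1}w,\qquad w_0=w-w_1=\delta^2Lw_1,$$
$$\|w\|_\delta^2=\delta^2(Lw_1,w)=\|w_0\|^2+\delta^2\ell(w_1,w_1).$$
This decomposition preserves $\mathcal N^\perp$. The spectral theorem gives $\|w\|_\delta\le\|w\|$, and $\|w\|_\delta^2\le\delta^2\ell(w,w)$ if $w\in V$. From the coercivity of $\ell$ and (4.2),
$$\|w_0\|+\delta\|w_1\|_{H^1}+\delta\|w\|+\|Bw\|\le C\|w\|_\delta .\tag{5.2}$$
The converse inequality recovers spatial regularity from regularity along trajectories.

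**Lemma 5.1.** *For all $w\in\mathcal G$, $\ \|w\|_\delta\le C(\|Bw\|+\delta\|w\|)$.*

*Proof.* Let $z=w_1$. By Lemma A.1, $\delta\|z\|_{H^1}+\delta^2\|z\|_{H^2}\le C\|w\|_\delta$. Define
$$T=\theta\cdot(\nabla z)\theta+2(\theta\cdot n)(\theta\cdot\mathcal Cz).$$
By (4.3), $T_o=0$. Thus $T\in D(K)$ and
$$\delta\,\|(1+\delta^2K^2)^{1/2}T\|\le C\|w\|_\delta .$$
Since $z$ is a gradient, the fourth moments of $\theta$ give $im_2J^*KT=3\Delta z+O(\|z\|_{H^1})$ in $L^2$. By Lemma A.1 again, $Lz=-im_2PJ^*KT+O(\|z\|_{H^1})$. Therefore
$$
\begin{aligned}
\|w\|_\delta^2=\delta^2(Lz,w)&\le m_2\,\delta\,\big|\langle(1+\delta^2K^2)^{1/2}T,Bw\rangle\big|+C\delta^2\|z\|_{H^1}\|w\|\\
&\le C\|w\|_\delta\,(\|Bw\|+\delta\|w\|).\qquad\square
\end{aligned}
$$

### 5.2. Stability on the complement of the eigenspace

**Lemma 5.2.** *For small $\delta$, the compression of $A$ to $\mathcal N^\perp$ is invertible, and*
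$$\|w\|_\delta\le C\sup_{0\neq w'\in\mathcal N^\perp}\frac{|(Aw,w')|}{\|w'\|_\delta},\qquad w\in\mathcal N^\perp .$$

*Proof.* For fixed $\delta$, the norm $\|\cdot\|_\delta$ is equivalent to the $L^2$ norm. Invertibility thus follows from the estimate and (4.6).

Suppose that the estimate fails. Along a subsequence there are $w=w^\delta\in\mathcal N^\perp$ with $\|w\|_\delta=1$ for which the supremum tends to zero. Put $\beta=Bw$, which is bounded, and $q=q_1(\cdot,1)$. By (4.5), (5.1) and (5.2),
$$\lambda\delta^2(w,w')+\langle q(\delta K)\beta,Bw'\rangle=o(1)\|w'\|_\delta\tag{5.3}$$
uniformly for $w'\in\mathcal N^\perp$. We examine in turn the intermediate, high and low parts of the spectrum of $\delta K$.

**Step 1.** Take $w'=w$. The imaginary part gives $\langle(\operatorname{Im}q)(\delta K)\beta,\beta\rangle\to0$. If $g$ is continuous and vanishes at $0$ and $\pm\infty$, then Lemma 4.1 shows that $|g|^2\le\tau+C_\tau\operatorname{Im}q$ for every $\tau>0$. Hence
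$$g(\delta K)\beta\to0\quad\text{for every such }g.\tag{5.4}$$

**Step 2.** Take $w'=w_0$. Since $\|w_0\|_\delta\le\|w_0\|\le1$ and $\delta^2\|w\|\to0$, we obtain $\langle(qb)(\delta K)\beta,Jw_0\rangle\to0$. Applying (5.4) to $g=qb-b^3$ gives
$$\langle b^3(\delta K)\beta,Jw_0\rangle\to0 .$$
As $\delta KJw_1$ is bounded, (5.4) with $g=b^3/k$ gives
$$\langle b^3(\delta K)\beta,Jw_1\rangle=\langle(b^3/k)(\delta K)\beta,\ \delta KJw_1\rangle\to0 .$$
Adding the two limits yields $\|b(\delta K)\beta\|^2\to0$. Since $|q-q(0)|^2\le\tau+C_\tau b^2$ for every $\tau>0$, equation (5.3) becomes
$$\lambda\delta^2(w,w')-m_2\langle\beta,Bw'\rangle=o(1)\|w'\|_\delta .\tag{5.5}$$

**Step 3.** Taking $w'=w$ in (5.5) gives $\|\beta\|\le C\delta\|w\|+o(1)$. By Lemma 5.1, $\delta\|w\|$ stays away from zero. Now $\delta w_0\to0$, and $\delta w_1$ is bounded in $V$. After extraction, $\delta w$ therefore converges in $L^2$ to some nonzero $z\in V\cap\mathcal N^\perp$.

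For $h\in D(K)$ we have
$$\langle\beta,h\rangle=\langle J(\delta w),c(\delta K)Kh\rangle\to\langle Jz,Kh\rangle,$$
so $\beta\rightharpoonup KJz$. Let $z'\in V\cap\mathcal N^\perp$ and $w'=z'/\delta$. Then $\|w'\|_\delta$ is bounded and $Bw'=c(\delta K)KJz'\to KJz'$ strongly. From (5.5) and (4.2) we get $\ell(z,z')=\lambda(z,z')$.

This identity also holds for $z'\in\mathcal N$, where both sides vanish. Thus $z\in\mathcal N$, which is a contradiction. $\square$

## 6. Derivation of the effective operators

### 6.1. The boundary layer

Near $\Gamma$ we write $x=y+\nu n(y)$ with $y\in\Gamma$ and $0<\nu<\bar\nu$. The space of profiles is $\mathcal H_0=L^2(\Gamma\times\mathbb R_+\times\mathbb S)$. A profile $U(y,\eta,\theta)$ is always extended to $\eta<0$ by
$$U(y,-\eta,\theta)=U(y,\eta,R_y\theta).\tag{6.1}$$
With $\hat U=\int_{\mathbb R}e^{-i\xi\eta}U\,d\eta$, the scalar product is
$$\langle U,U'\rangle_0=\frac1{4\pi}\int_\Gamma\int_{\mathbb R}\int_{\mathbb S}\hat U\,\overline{\hat U'}\,d\theta\,d\xi\,dy .$$
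Let $K_0=-i\theta_n\partial_\eta$ be the self-adjoint operator that multiplies $\hat U$ by $\theta_n\xi$. Define
$$\mathcal T_\delta U(x,\theta)=\delta^{-1/2}U(y,\nu/\delta,\theta)\quad\text{for }\nu<\bar\nu,$$
and $\mathcal T_\delta U=0$ elsewhere. The Jacobian $\det(I+\nu\mathcal C(y))$ tends to $1$ with $\nu$. Hence the maps $\mathcal T_\delta:\mathcal H_0\to\mathcal H$ are uniformly bounded and $\langle\mathcal T_\delta U,\mathcal T_\delta U'\rangle\to\langle U,U'\rangle_0$.

**Lemma 6.1.** *For every bounded continuous $g$ and every $U\in\mathcal H_0$,*
$$\|g(\delta K)\mathcal T_\delta U-\mathcal T_\delta\,g(K_0)U\|\to0 .$$

*Proof.* Smooth compactly supported functions on $\Gamma\times\mathbb R\times\mathbb S$ satisfying (6.1) form a dense subspace invariant under $e^{itK_0}$. They are therefore a core for $K_0$. For such $U$ and small $\delta$, the function $\mathcal T_\delta U$ is smooth and $(\mathcal T_\delta U)_o=0$. Differentiation gives
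$$\delta K\mathcal T_\delta U=\mathcal T_\delta K_0U+O(\delta).$$
By density, this proves the lemma for $g=(k\pm i)^{-1}$.

The functions $g$ for which the lemma holds form a uniformly closed algebra, which thus contains $C_0(\mathbb R)$. For general $g$, use $g\chi$ and $\chi$, with $\chi\in C_c(\mathbb R)$, to obtain the result for the profiles $\chi(K_0)U$. These are dense. $\square$

The next lemma describes the layer created by a function that violates the reflection law.

**Lemma 6.2.** *Let $h\in C^\infty(\overline\Omega\times\mathbb S)$ and $s_h=-2i\theta_nh_o$. Define $\Sigma_h\in\mathcal H_0$ by $\hat\Sigma_h=c(\theta_n\xi)\,s_h$. Then*
$$b(\delta K)h=\delta^{1/2}\big(\mathcal T_\delta\Sigma_h+o(1)\big)\quad\text{in }\mathcal H .$$

*Proof.* Let $\chi\in C_c^\infty(\mathbb R)$ be equal to $1$ near $0$. For $\eta>0$ set $U=\chi(\eta)h_o$ and $U'=i\theta_n\chi'(\eta)h_o$. The function $\tilde h=h-\delta^{1/2}\mathcal T_\delta U$ is smooth and $\tilde h_o=0$. Moreover $\delta K\tilde h=\delta^{1/2}\mathcal T_\delta U'+O(\delta)$. By Lemma 6.1,
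$$b(\delta K)h=c(\delta K)\,\delta K\tilde h+\delta^{1/2}b(\delta K)\mathcal T_\delta U=\delta^{1/2}\mathcal T_\delta\big(c(K_0)U'+b(K_0)U\big)+o(\delta^{1/2}).$$
The extension of $U$ has the jump $2h_o$ at $\eta=0$, and $-i\theta_n\partial_\eta U=-U'$ elsewhere. Hence $\theta_n\xi\,\hat U+\hat U'=s_h$. $\square$

We say that a bounded sequence $\beta^\delta\in\mathcal H$ has the *layer limit* $U$ if $\mathcal T_\delta^*\beta^\delta\rightharpoonup U$. By Lemma 6.1, $g(\delta K)\beta^\delta$ then has the layer limit $g(K_0)U$.

**Lemma 6.3.** *Suppose that $\|w^\delta\|_\delta$ is bounded. Along a subsequence, $Jw_0^\delta$ and $\delta KJw_1^\delta$ have layer limits of the form $\theta_ne_0(y,\eta)$ and $\theta_n^2e_1(y,\eta)$. Consequently $Bw^\delta$ has a layer limit $U$ with*
$$\hat U=c(\theta_n\xi)\,\theta_n^2\,e(y,\xi).\tag{6.2}$$

*Proof.* Let $z^\delta$ be curl free and bounded in $L^2(\Omega)^d$. Let $Y$ be a weak limit in $L^2(\Gamma\times\mathbb R_+)^d$ of $\delta^{1/2}z^\delta(y+\delta\eta n)1_{\delta\eta<\bar\nu}$. For $\psi\in C_c^\infty(\Gamma\times(0,\infty))$, set
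$$\psi^\delta=\delta^{1/2}\psi(y,\nu/\delta),\qquad\text{so that}\qquad\nabla\psi^\delta=\delta^{-1/2}(\partial_\eta\psi)(y,\nu/\delta)\,n+O_{L^2}(\delta).\tag{6.3}$$
Passing to the limit in $\int_\Omega (z_i^\delta\partial_j\psi^\delta-z_j^\delta\partial_i\psi^\delta)=0$ shows that $Y_in_j-Y_jn_i$ is independent of $\eta$. Being square integrable, it vanishes. Thus $Y$ is parallel to $n$.

Apply this to $w_0^\delta$ and to each row of $\delta\nabla w_1^\delta$. Since this matrix is symmetric, its limit is a multiple of $n\otimes n$. This proves the first assertion. The second follows from $Bw=b(\delta K)Jw_0+c(\delta K)\delta KJw_1$, with $e=\xi\hat e_0+\hat e_1$. $\square$

### 6.2. Some velocity integrals

When the argument $\omega$ is omitted in a limiting formula, it is equal to $1$. If $Q$ is a homogeneous polynomial of degree $2j+2$, then (4.1) gives
$$\int_{\mathbb S}D_j(\theta_n\xi)\,Q(\theta)\,d\theta=-\int_{\mathbb R^d}\frac{Q(v)M(v)}{1+i0-\xi v_n}\,dv .\tag{6.4}$$
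Let $I_j(\xi)$ be this integral for $Q=\theta_n^{2j+2}$. These functions are even and continuous. By (4.4),
$$\varepsilon=1+I_0=\xi^2I_1,\qquad I_1=-3+\xi^2I_2,\qquad I_2=-15+\xi^2I_3 .$$
In particular $I_1$ never vanishes, and
$$I_3-\frac{I_2^2}{I_1}=\frac{15I_1-3I_2}{\xi^2I_1}=\frac{15}{\xi^2}-\frac3{\xi^4}-\frac9{\xi^2\varepsilon}.\tag{6.5}$$
The left side is continuous at $0$. The right side is $O(\xi^{-2})$ at infinity, since $\varepsilon\to1$. Thus $\zeta$ is well defined. We shall use
$$\int_{\mathbb R}\Big(I_3-\frac{I_2^2}{I_1}\Big)d\xi=2\pi\zeta,\qquad\int_{\mathbb R}I_1\,d\xi=i\pi\int|v_n|^3M\,dv=2\pi i\sqrt{2/\pi}.\tag{6.6}$$
To prove the second formula, take first $\operatorname{Im}\omega>0$, symmetrize in $v_n$ and use
$$\int_{\mathbb R}\frac{\omega\,d\xi}{\omega^2-\xi^2v_n^2}=-\frac{i\pi}{|v_n|}.$$
Then let $\omega\to1$. Lemma 4.1 provides the dominating function $C(1+\xi^2)^{-1}$.

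### 6.3. Computation of the Schur complement

By Lemma 5.2, for $u\in\mathcal N$ there is a unique $w_u\in\mathcal N^\perp$ such that $A(u+w_u)\in\mathcal N$. We set $A_{\rm eff}u=A(u+w_u)$.

**Lemma 6.4.** *Under assumption* (5.1),
$$\|w_u\|_\delta\le C\delta^{\kappa/2}\|u\|,\qquad A_{\rm eff}=2(\omega-H_\lambda^\delta)+o(\delta^\kappa).$$

*Proof.* Since $\mathcal N$ has finite dimension, we may fix $u=\nabla\phi$ and $u'=\nabla\phi'$ in $\mathcal N$. Primes on $h$ and on boundary coefficients refer to $u'$. In scalar products of $\mathcal H$, functions of $k$ are evaluated at $\delta K$.

**Case (N).** Put $h=KJu$. By (4.3), $s_h=4\theta_n^2\,\theta\cdot\mathcal Cu$. For $w\in\mathcal N^\perp$, we have $(u,w)=0$, and $\langle h,KJw_1\rangle=0$ by (4.2). Hence (4.4) and (4.5) give
$$
\begin{aligned}
(Au,w)&=\delta\langle kD_1h,Jw_0\rangle+\delta\langle k^2D_2h,\delta KJw_1\rangle\\
&=\delta\langle q_1c\,(bh),Jw_0\rangle+\delta\langle q_2b\,(bh),\delta KJw_1\rangle .
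\end{aligned}
$$
Take any sequence $w\in\mathcal N^\perp$ with $\|w\|_\delta\le1$. By Lemmas 6.1–6.3, along a subsequence,
$$\delta^{-3/2}(Au,w)\to\langle(q_1c)(K_0)\Sigma_h,\theta_ne_0\rangle_0+\langle(q_2b)(K_0)\Sigma_h,\theta_n^2e_1\rangle_0 .$$
Both terms vanish, because $s_h$ is odd in the tangential part of $\theta$. Therefore $|(Au,w)|\le o(\delta^{3/2})\|w\|_\delta$ on $\mathcal N^\perp$. Lemma 5.2 gives $\|w_u\|_\delta=o(\delta^{3/2})$. By (4.6),
$$(Aw_u,u')=(A\bar u',\bar w_u)=o(\delta^3).$$

It remains to compute
$$(Au,u')=(\omega-\omega^{-1}-\delta^2\lambda\omega^{-3})(u,u')+\delta^2\langle q_2\,bh,bh'\rangle .$$
The first coefficient is $2(\omega-1)-\delta^2\lambda+O(\delta^4)$. By Lemmas 6.1 and 6.2 and formula (6.4), the last term divided by $\delta^3$ tends to
$$\frac1{4\pi}\int_\Gamma\int_{\mathbb R}\int_{\mathbb S}D_2(\theta_n\xi)\,s_h\bar s_{h'}=\frac4\pi\int_{\mathbb R}I_1\,d\xi\int_\Gamma\mathcal Cu\cdot\mathcal C\bar u' .$$
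By (6.6), this is $2(Z_\lambda u,u')$, as required.

**Case (D).** Set $\alpha_j=\partial_\nu^j\phi|_\Gamma$. On $\Gamma$ we have $\nabla\phi=0$ and $\nabla^2\phi=\alpha_2\,n\otimes n$. Hence $Ju\in D(K^2)$, and we now put
$$h=K^2Ju=-\nabla^3\phi(\theta,\theta,\theta).$$
Differentiating $\nabla^2\phi=\alpha_2\,n\otimes n$ along a tangent vector $\tau$ gives $\nabla^3\phi(\tau,\tau,n)=\alpha_2\,\tau\cdot\mathcal C\tau$. It follows that
$$s_h=2i\theta_n^2\big(\alpha_3\theta_n^2+3\alpha_2\,\theta\cdot\mathcal C\theta\big).\tag{6.7}$$

*The size of the corrector.* By (4.2) and density, $m_2\langle h,Jw\rangle=\lambda(u,w)$ for all $w\in\mathcal G$. For $w\in\mathcal N^\perp$, (4.4) and (4.5) then give
$$(Au,w)=\delta^2\langle q_2\,bh,Bw\rangle,\qquad(Aw,u')=\delta^2\langle q_2Bw,bh'\rangle .\tag{6.8}$$
Lemma 6.2 gives $\|bh\|=O(\delta^{1/2})$. Hence $\|w_u\|_\delta=O(\delta^{5/2})$ by Lemma 5.2.

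*The profile of the corrector.* Along a subsequence, $\delta^{-5/2}Bw_u$ has a layer limit $U$ of the form (6.2). Take for $w$ the projection onto $\mathcal N^\perp$ of the field $\nabla\psi^\delta$ in (6.3). Since $\nabla\psi^\delta\rightharpoonup0$, its projection onto $\mathcal N$ tends to zero. Therefore
$$Bw=\mathcal T_\delta\,b(K_0)(\theta_n\partial_\eta\psi)+o(1).$$
Divide the equation $(Aw_u,w)+(Au,w)=0$ by $\delta^{5/2}$. The first term of (4.5) contributes $O(\delta)$, by (5.2). In the limit,
$$\big\langle q_1(K_0)U+q_2(K_0)\Sigma_h,\ b(K_0)(\theta_n\partial_\eta\psi)\big\rangle_0=0 .$$
The functions $\partial_\eta\psi$ are dense in $L^2(\Gamma\times\mathbb R_+)$. Consequently
$$\int_{\mathbb S}\theta_n\,b(K_0)\big(q_1(K_0)U+q_2(K_0)\Sigma_h\big)\,d\theta=0$$
for $\eta>0$, and also for $\eta<0$ by (6.1). Taking the Fourier transform and dividing by $\xi$, we find
$$I_1(\xi)\,e(y,\xi)+\int_{\mathbb S}\theta_n^2D_2(\theta_n\xi)\,s_h\,d\theta=0 .\tag{6.9}$$
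This determines $U$, so the whole sequence has this layer limit.

*The expansion.* Using (4.4) twice in (4.5),
$$(Au,u')=(\omega-\omega^{-1}-\delta^2\lambda\omega^{-3})(u,u')-\delta^4m_4\omega^{-5}\langle h,h'\rangle+\delta^4\langle q_3\,bh,bh'\rangle .$$
By (5.1), the first coefficient equals $2(\omega-1)-\delta^2\lambda+\frac54\delta^4\lambda^2+O(\delta^6)$. By (4.1) and the Gaussian sixth moments,
$$m_4\langle h,h'\rangle=\int_\Omega6\,\nabla^3\phi:\nabla^3\bar\phi'+9\,\nabla\Delta\phi\cdot\nabla\Delta\bar\phi' .$$
We add $(Aw_u,u')$, computed from (6.8) and (6.9). The result is
$$(A_{\rm eff}u,u')=2\Big(\big(\omega-1-\tfrac12\delta^2\lambda-\delta^4S_\lambda\big)u,u'\Big)+\frac{\delta^5}{4\pi}\int_\Gamma\int_{\mathbb R}F\,d\xi\,dy+o(\delta^5),$$
where, with $D_j=D_j(\theta_n\xi)$,
$$F=\int_{\mathbb S}D_3\,s_h\bar s_{h'}\,d\theta-\frac1{I_1}\int_{\mathbb S}\theta_n^2D_2\,s_h\,d\theta\int_{\mathbb S}\theta_n^2D_2\,\bar s_{h'}\,d\theta .$$

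To evaluate $F$ we use (6.4) and (6.7). Under the Gaussian measure, $v\cdot\mathcal Cv$ is independent of $v_n$, with mean $\operatorname{tr}\mathcal C$ and variance $2|\mathcal C|^2$. Set $\mu=3\alpha_2\operatorname{tr}\mathcal C$. Then
$$
\begin{aligned}
\tfrac14F={}&I_3\alpha_3\bar\alpha_3'+I_2(\alpha_3\bar\mu'+\mu\bar\alpha_3')+I_1\big(\mu\bar\mu'+18|\mathcal C|^2\alpha_2\bar\alpha_2'\big)-\frac{(I_2\alpha_3+I_1\mu)(I_2\bar\alpha_3'+I_1\bar\mu')}{I_1}\\
={}&\Big(I_3-\frac{I_2^2}{I_1}\Big)\alpha_3\bar\alpha_3'+18\,I_1|\mathcal C|^2\alpha_2\bar\alpha_2' .
\end{aligned}
$$
By (6.6) and (3.2), the coefficient of $\delta^5$ is $2(Z_\lambda u,u')$. $\square$

## 7. Analysis of the time-dependent problem

### 7.1. Proof of Theorem 3.2

The group $e^{-it\mathbb H^\delta}$ is unitary and commutes with conjugation. The operators $e^{-itH_\lambda^\delta}$ are contractions for $t\ge0$. By (2.2) and density, it suffices to treat the data $\Phi u$ with $u$ in a single eigenspace $\mathcal N_\lambda$. We prove that
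$$\sup_{t\ge0}\ e^{-\sigma\delta^\kappa t}\,\big\|\Pi e^{-it\mathbb H^\delta}\Phi u-e^{-itH_\lambda^\delta}u\big\|\to0\tag{7.1}$$
whenever $\sigma\ge0$ and $\sigma+\gamma_\lambda^->0$. The choices $\sigma=1$ and $\sigma=0$ give the two assertions of the theorem.

**Step 1: the effective resolvent.** Put $G=H_\lambda^\delta-i\sigma\delta^\kappa$. For real $s$, let $\Delta(s)$ be the distance from $s$ to the spectrum of the Hermitian operator $1+\frac12\delta^2\lambda+\delta^4S_\lambda$. This operator differs from $G$ by $O(\delta^\kappa)$, and $\operatorname{Im}G\le-(\sigma+\gamma_\lambda^-)\delta^\kappa$. Hence
$$\|(s-G)^{-1}\|\le\frac C{\delta^\kappa+\Delta(s)} .\tag{7.2}$$
Define
$$\rho(s)=\frac1{2\pi i}\big[(s-G^*)^{-1}-(s-G)^{-1}\big].$$
The resolvent identity gives $\|\rho(s)\|\le C\delta^\kappa(\delta^\kappa+\Delta(s))^{-2}$. By residues,
$$\int_{\mathbb R}e^{-its}\rho(s)\,ds=e^{-itG},\qquad t\ge0 .\tag{7.3}$$
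Fix $\Lambda\ge1$ and let $\mathcal I=\{s:\Delta(s)\le\Lambda\delta^\kappa\}$. With $C$ independent of $\Lambda$,
$$|\mathcal I|\le C\Lambda\delta^\kappa,\qquad\int_{\mathbb R\setminus\mathcal I}\|\rho(s)\|\,ds\le C/\Lambda .\tag{7.4}$$

**Step 2: the exact resolvent.** For $s\in\mathcal I$, the frequency $\omega=s+i\sigma\delta^\kappa$ satisfies (5.1). By Lemma 6.4 and (7.2), $A_{\rm eff}$ is invertible for small $\delta$. With Lemma 5.2, this shows that $A(\omega)$ is invertible and
$$A(\omega)^{-1}u=z+w_z,\qquad z=A_{\rm eff}^{-1}u .$$
By (5.2), $\|w_z\|\le C\delta^{\kappa/2-1}\|z\|=o(1)\|z\|$. Therefore, uniformly on $\mathcal I$,
$$A(\omega)^{-1}u=\tfrac12(s-G)^{-1}u+o(\delta^{-\kappa}).\tag{7.5}$$
The operator $G$ also has the symmetry (4.6). Hence (7.5) holds with $A(\omega)^*$ and $G^*$ as well.

**Step 3: integration in frequency.** For $a>0$ and $\mu\in\mathbb R$, put
$$\varphi_{t,a}(\mu)=\frac1\pi\int_{\mathcal I}\frac{a\,e^{-its}}{(s-\mu)^2+a^2}\,ds .$$
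If $\sigma>0$, let $\varphi_t=\varphi_{t,\sigma\delta^\kappa}$. If $\sigma=0$, let $\varphi_t$ be the bounded pointwise limit of $\varphi_{t,a}$ as $a\downarrow0$. By the spectral theorem,
$$\varphi_{t,a}(\mathbb H^\delta)=\frac1{2\pi i}\int_{\mathcal I}e^{-its}\big[(\mathbb H^\delta-s-ia)^{-1}-(\mathbb H^\delta-s+ia)^{-1}\big]\,ds .$$
We insert the formulas of Lemma 4.2. When $\sigma=0$, we let $a\downarrow0$ at fixed $\delta$. This is allowed because $A$ is norm continuous on $\mathcal U$ and invertible on the compact set $\mathcal I$. Using (7.4) and (7.5), we obtain, uniformly in $t$,
$$\Pi\varphi_t(\mathbb H^\delta)\Phi u=\int_{\mathcal I}e^{-its}\rho(s)u\,ds+o(1),\tag{7.6}$$
$$\big(\varphi_0(\mathbb H^\delta)\Phi u,\Phi u\big)=2\int_{\mathcal I}(\rho(s)u,u)\,ds+o(1)\ \ge\ 2\|u\|^2-C/\Lambda+o(1).\tag{7.7}$$

Since $\|\Phi u\|^2=2\|u\|^2$, the last inequality controls all the remaining frequencies. Indeed, positivity of the Poisson kernel gives, for $t\ge0$,
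$$\big|e^{-\sigma\delta^\kappa t}e^{-it\mu}-\varphi_t(\mu)\big|\le1-\varphi_0(\mu)\le1 .$$
Hence
$$\big\|\big(e^{-\sigma\delta^\kappa t}e^{-it\mathbb H^\delta}-\varphi_t(\mathbb H^\delta)\big)\Phi u\big\|^2\le\big((1-\varphi_0(\mathbb H^\delta))\Phi u,\Phi u\big)\le C/\Lambda+o(1).$$
Together with (7.3), (7.4) and (7.6), this bounds the upper limit of (7.1) by $C\Lambda^{-1/2}$. As $\Lambda$ is arbitrary, the theorem follows. $\square$

### 7.2. Proof of Corollary 3.3

For each $\lambda$, we have $e^{-isH_\lambda^\delta}=e^{-is}+O(\delta^2)$ on $0\le s\le2\pi$. For any complex field $w$,
$$\frac1\pi\int_0^{2\pi}\|\operatorname{Re}(e^{-is}w)\|^2ds=\|w\|^2 .$$
Truncating the sum over $\lambda$ and applying Theorem 3.2 gives
$$W^\delta(t)=\sum_\lambda\|e^{-itH_\lambda^\delta}u_\lambda\|^2+o(1),$$
uniformly on the stated time intervals. Finally, $z(t)=e^{-itH_\lambda^\delta}u_\lambda$ satisfies
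$$\frac d{dt}\|z\|^2=-2\delta^\kappa\operatorname{Im}(Z_\lambda z,z).$$
This gives the two bounds. Under the assumptions of the last assertion, both bounding sums decrease continuously and strictly from $\|E_0\|^2+\|j_0\|^2$ to $0$ as $\tau$ goes from $0$ to $\infty$. The two equivalences follow. $\square$

## Appendix A. Technical lemmas

**Lemma A.1.** *The space $V$ is dense in $\mathcal G$, the form $\ell$ is coercive on $V$ for the $H^1$ norm, and $L$ has compact resolvent. For $z\in D(L)$,*
$$\|z\|_{H^2}\le C\|Lz\|,\qquad\|Lz+3P\Delta z\|\le C\|z\|_{H^1}.$$
*The eigenfields are smooth on $\overline\Omega$ and solve the problems stated in Section 3.1.*

*Proof.* In case (D), $V=\nabla H^2_0(\Omega)$. In case (N), $V$ consists of the gradients of the functions in the domain of the Neumann Laplacian. In both cases $V$ is dense in $\mathcal G$, and smooth fields are dense in $V$. No nonzero constant field is tangent to $\Gamma$ everywhere, so Rellich's theorem gives coercivity and compactness.

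Integration by parts and tangential differentiation of $u\cdot n=0$ give the classical identity (see [10, §3.1])
$$\ell(u,u')=3(\operatorname{div}u,\operatorname{div}u')+2\int_\Gamma\mathcal Cu\cdot\bar u',\qquad u,u'\in V.\tag{A.1}$$
Write $z=\nabla\phi$ and $Lz=\nabla g$. We use standard elliptic regularity [19].

*Case (D).* The boundary term vanishes, and $3\Delta^2\phi=-\Delta g\in H^{-1}(\Omega)$ with $\phi\in H_0^2(\Omega)$. Hence $\|\phi\|_{H^3}\le C\|Lz\|$. One integration by parts gives $Lz=-3P\Delta z$. For an eigenfield, $g=\lambda\phi$, and smoothness follows by iteration.

*Case (N).* We have $\|\nabla_\Gamma\psi\|_{H^{-1/2}(\Gamma)}\le C\|\nabla\psi\|$ for $\psi\in H^1(\Omega)$. There is therefore $\chi\in H^1(\Omega)$ with
$$(\nabla\chi,\nabla\psi)=2\int_\Gamma\mathcal Cz\cdot\nabla_\Gamma\bar\psi\quad\text{for all }\psi\in H^1(\Omega),\qquad\|\nabla\chi\|\le C\|z\|_{H^1}.$$
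This function is harmonic and $\partial_\nu\chi=2\operatorname{div}_\Gamma(\mathcal Cz)$. For $\nabla\psi\in V$, (A.1) gives $(3\Delta\phi+g-\chi,\Delta\psi)=0$. Since $\Delta\psi$ ranges over all $L^2$ functions of mean zero,
$$3\Delta\phi+g=\chi+\text{constant}.\tag{A.2}$$
Thus $Lz+3\Delta z=\nabla\chi$ and $\Delta z\in\mathcal G$. Neumann regularity gives $\|z\|_{H^2}\le C\|Lz\|$.

For an eigenfield, we may take $g=\lambda\phi$. If $\phi\in H^{s+1}$ with $s\ge1$, then $\chi\in H^s$, and (A.2) gives $\phi\in H^{s+2}$. Hence $\phi$ is smooth. Applying $\Delta$ and $\partial_\nu$ to (A.2) gives the stated problem. $\square$

**Proof of Lemma 3.1.** At a point of $\Gamma$ farthest from the origin, all principal curvatures are nonzero. Thus $\Gamma_0=\{y\in\Gamma:\mathcal C(y)\neq0\}$ is open and nonempty.

*Case (D).* Suppose that $\operatorname{Im}(Z_\lambda u,u)=0$ with $u=\nabla\phi$. By (3.2), $\partial_\nu^3\phi=0$ on $\Gamma$ and $\partial_\nu^2\phi=0$ on $\Gamma_0$. All four Cauchy data of $\phi$ therefore vanish on $\Gamma_0$. Its extension by zero across $\Gamma_0$ solves the elliptic equation $3\Delta^2\phi+\lambda\Delta\phi=0$, and is thus real analytic [12, 13]. Since $\Omega$ is connected, $\phi=0$.

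*Case (N).* By (3.1), $\operatorname{Im}(Z_\lambda u,u)=0$ means that $\mathcal Cu=0$ on $\Gamma$. Then $\chi$ is constant in (A.2). After adding a constant to $\phi$, we obtain (3.3).

Finally, the continuous map $u\mapsto\mathcal Cu|_\Gamma$ has infinite rank on $V$, since any smooth function on $\Gamma$ has a smooth extension with zero normal derivative. The eigenspaces are finite dimensional and span a dense subspace of $V$. The map is therefore nonzero on infinitely many of them. $\square$
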